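\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\rap}{\mathrm{RapDec}(R)}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Multi-parameter local smoothing]{Sharp local smoothing estimates for multi-parameter families of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the endpoint, the $L^p$ Sobolev regularity of averages over any nondegenerate $(n+1)$-dimensional family of plane curves, for every $n$ and every $1<p<\infty$. The full range was previously known only for $n\le 2$. As an application, we solve the two local smoothing problems for ellipses raised by Lee, Lee and Oh. The proof rests on a new variable coefficient wave envelope estimate at the exponent $n(n+1)/2+1$.
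\end{abstract}

\maketitle

\section{Introduction}

Consider a family of plane curves $y=\phi(x,z)$ indexed by $z\in\R^{n+1}$, and the averaging operator
\begin{equation}\label{defA}
Af(z):=\int_\R f(x,\phi(x,z))\,a(x,z)\,dx .
\end{equation}
The amplitude $a$ is smooth with compact support, and $\phi$ is real and smooth near that support. The family is called nondegenerate, or cinematic, if
\begin{equation}\label{nondeg}
\det\big(\nabla_z\phi,\ \partial_x\nabla_z\phi,\ \dots,\ \partial_x^n\nabla_z\phi\big)\neq0
\end{equation}
on the support of $a$. The model is the family of polynomials of degree at most $n$. Circles give an example with $n=2$, and ellipses give one with $n=4$. Our main result determines how much $A$ smooths in $L^p$.

\begin{theorem}\label{main}
Let $n\ge1$ and $1<p<\infty$, and assume \eqref{nondeg}. If
\[
\si<\si(p,n):=\min\Big\{\frac np,\ \min_{1\le k\le n}\Big(\frac1k+\frac{k^2-k-2}{2kp}\Big)\Big\},
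\]
then
\begin{equation}\label{mainineq}
\|Af\|_{L^p_\si(\R^{n+1})}\lesssim\|f\|_{L^p(\R^2)} .
\end{equation}
If $a\not\equiv0$, then \eqref{mainineq} fails for every $\si>\si(p,n)$.
\end{theorem}

The critical exponents are
\[
p_k:=\frac{k(k+1)}2+1,\qquad\text{that is,}\qquad p_0,p_1,p_2,\ldots=1,2,4,7,11,\dots .
\]
The function $p\mapsto p\,\si(p,n)$ equals $k$ at $p_k$ for $0\le k\le n$, is affine between these points, and equals $n$ for $p\ge p_n$. In particular, \eqref{mainineq} holds for all $\si<n/p$ if and only if $p\ge p_n$.

Our main application concerns ellipses. For $b\in\R^2$ and a positive definite symmetric $2\times2$ matrix $M$, set
\[
\mathcal Ef(b,M):=\chi(M)\int_0^{2\pi}f\big(b+M(\cos\theta,\sin\theta)\big)\,d\theta,
\]
where $\chi\not\equiv 0$ is smooth and compactly supported in the set of matrices under consideration.

\begin{theorem}\label{ellipse}
Let $2\le p<\infty$.
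\begin{enumerate}
\item[(a)] If $M$ ranges over positive diagonal matrices, then $\mathcal E$ maps $L^p(\R^2)$ to $L^p_\si(\R^4)$ for
\[
\si<\min\Big\{\frac12,\ \frac14+\frac1p,\ \frac3p\Big\}.
\]
\item[(b)] If $M$ ranges over all positive definite symmetric matrices, then $\mathcal E$ maps $L^p(\R^2)$ to $L^p_\si(\R^5)$ for
\[
\si<\min\Big\{\frac12,\ \frac13+\frac2{3p},\ \frac14+\frac5{4p},\ \frac4p\Big\}.
\]
\end{enumerate}
In both cases the estimate fails when $\si$ exceeds the stated minimum.
\end{theorem}

For $n=1$, Theorem \ref{main} is the classical fixed-time estimate, with a gain of $1/p$ derivatives when $p\ge2$. Any further gain comes from integrating in the remaining parameters, and is known as local smoothing. For $n=2$ and circles, the theorem is Sogge's local smoothing conjecture for the wave equation in the plane \cite{So}. This was proved by Guth, Wang and Zhang \cite{GWZ} and extended to variable coefficients by Gao, Liu, Miao and Xi \cite{GLMX}.

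The problem for $n\ge3$ arose from multi-parameter maximal functions. Zahl \cite{Z} conjectured a local smoothing estimate for such families at large $p$. Chen, Guo and Yang \cite{CGY} confirmed it, obtaining the gain $n/p-\e$ for sufficiently large $p$. Lee, Lee and Oh \cite{LLO} proved the gain $3/p-\e$ in case (a) for $p\ge12$, and the gain $4/p-\e$ in case (b), away from circles, for $p\ge20$. They asked for the optimal ranges of $p$. They also found the necessary condition $\si\le\frac14+\frac1p$ in case (a), and left open whether it can be attained \cite[Section 2.3]{LLO}. Theorem \ref{ellipse} answers these questions. The optimal ranges are $p\ge8$ and $p\ge11$, and the order of smoothing is determined below these exponents as well. To our knowledge, Theorem \ref{main} is new for all $n\ge3$ and $4<p<n(n+1)$.

Our approach comes from the work of Gan, Maldague and Oh \cite{GMO} on a different operator, the average over dilates of a single curve in $\R^n$. They proved a wave envelope estimate adapted to moment curves above $L^4$, and derived local smoothing from it by descending through the critical exponents with $L^\infty$ bounds. We follow that plan with a wave envelope estimate of a different form.

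\subsection{Main obstacle}

Take $n=3$ and $p=7$. Suppose that $|f|\le1$ and that $f$ has frequency about $R$ in $y$. For an interval $I$ write
\begin{equation}\label{defT}
T_If(z):=\int_If(x,\phi(x,z))\,dx,\qquad T:=T_{[0,1]} .
\end{equation}
The goal is $\int|Tf|^7\lessapprox R^{-3}$. The known case $n=2$ gives $\int|Tf|^4\lessapprox R^{-2}$.

Decoupling reaches the power $R^{-3}$ only at $p=12$. A sharp $L^7$ square function estimate would lead to $\int(\sum_{|I|=R^{-1/3}}|T_If|^2)^{7/2}$. In \cite{GWZ} the corresponding quantity is an $L^2$ norm, and Plancherel's theorem converts it into a sum over wave envelopes. That tool is not available in $L^{7/2}$. In fact, it is observed in \cite[Section 2.1]{GMO} that the $L^7$ square function for the anisotropic neighborhood of the moment curve has no such description. The sum above can be as large as $R^{-1/3}$, so its $L^\infty$ bound and the $L^4$ estimate yield only $R^{-5/2}$. In addition, $\phi$ is not linear in $z$, so there is no fixed cone containing the Fourier support of $Tf$.

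\subsection{Ideas of the proof of Theorem \ref{main} for \texorpdfstring{$n=3$}{n=3}}

We keep subdividing below the scale $R^{-1/3}$. Apart from technical terms, our wave envelope estimate reads
\begin{equation}\label{sketch}
\int|Tf|^7\lessapprox\sup_{\de\le\rho,\ \de\rho^2\le R^{-1}}\ \sum_{|J|=\rho}\int\Big(\sum_{I\subset J,\ |I|=\de}|T_If|^2\Big)^{7/2}.
\end{equation}
The inner sum is now at most $\de\rho\le R^{-2/3}$. Taking out its power $3/2$ gains $R^{-1}$, and the $L^4$ estimate bounds the rest by $R^{-2}$.

To prove \eqref{sketch}, we refine the square function at scale $\de$ by a small power $K$ of $R$. It splits into a low part, which is the square function at scale $\de/K$, and a high part, made of products over separated subintervals. After any of the rescalings we use, the frequencies of the high part lie near a curve $a_0\Gamma+a_1\Gamma'$, where $\Gamma(t)=(1,t,t^2/2,t^3/6)$. At worst this is a parabola, so decoupling is available in $L^5$. We iterate it for the quantity $\int|F|^5G^{-3/2}$, where $F$ is the high part and $G$ is a locally constant majorant of $F$. This quantity has the homogeneity of $\int |F|^{7/2}$, and the iteration takes the place of Plancherel's theorem.

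If $\de<R^{-1/3}$, the iteration ends at a term on the right of \eqref{sketch}. If $\de\ge R^{-1/3}$, it ends at $\sum_I\int|T_If|^7$. In that case we rescale each $I$, freeze the coefficients, and apply the square function estimate for the moment curve to reach a much finer scale.

\subsection{Remarks}

We do not treat the endpoint $\si=\si(p,n)$.

In \cite[Section 2.3]{LLO} it is remarked, without details, that $\si\le\frac14+\frac1p$ is necessary for rotated ellipses too. In the example used there, the rotation angle is confined to an interval of length $R^{-1/4}$. Taking this into account gives $\si\le\frac14+\frac5{4p}$, in agreement with Theorem \ref{ellipse}(b).

For recent work on moment curves that continues \cite{GMO}, see \cite{GOS,JO}. Multi-parameter local smoothing for cones over quadratic manifolds is studied in \cite{Sch}.

\subsection{Organization of the paper}

Section \ref{sec:env} states the wave envelope estimate, Theorem \ref{env}. Section \ref{sec:red} reduces Theorem \ref{main} to a frequency localized bound, Theorem \ref{mainest}. Sections \ref{sec:setup} and \ref{sec:kak} prove two recursive inequalities, which are iterated in Section \ref{sec:iter}. The induction on the number of parameters is in Section \ref{sec:ind}, ellipses are treated in Section \ref{sec:ell}, and the examples are in Section \ref{sec:sharp}. The logical order is
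\[
\text{Propositions \ref{sq} and \ref{kak}}\Longrightarrow\text{Theorem \ref{env}}\Longrightarrow\text{Theorem \ref{mainest}}\Longrightarrow\text{Theorem \ref{main}}.
\]

\subsection{Notations}\hfill

\smallskip
\noindent$\bullet$ $X\lessapprox Y$ means $X\le C_\e R^\e Y$ for each $\e>0$. A quantity is $\rap$ if it decays faster than every power of $R$.

\smallskip
\noindent$\bullet$ For dyadic $\de\le1$, $\I_\de$ is the partition of $[0,1)$ into intervals $I=[x_I,x_I+\de)$.

\smallskip
\noindent$\bullet$ $\gamma_d(t):=(t,t^2/2!,\dots,t^d/d!)$, and $\Gamma(t):=(1,\gamma_n(t))\in\R^{n+1}$.

\smallskip
\noindent$\bullet$ A function $f\in L^2([0,1]\times\R)$ \emph{has frequency $R$} if $f(x,y)=\int_{R/2\le|\eta|\le2R}e^{i\eta y}\hat f(x,\eta)\,d\eta$. We write $P_R$ for the usual smooth Littlewood--Paley projection in $y$ to this range. For such $f$ we have $f=(P_{R/2}+P_R+P_{2R})f$.

\section{Wave envelope estimates}\label{sec:env}

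Let $\Om\subset\R^{n+1}$ be bounded and measurable, and let $\Om^*$ be its open $c_0$-neighborhood. We assume that $\phi$ is smooth on $[0,1]\times\Om^*$ and satisfies there
\begin{equation}\label{H}
|\partial_x^j\partial_z^\alpha\phi|\le C_{j,\alpha}\quad(j\ge0,\ |\alpha|\ge1),\qquad
\big|\det(\nabla_z\phi,\dots,\partial_x^n\nabla_z\phi)\big|\ge c_0 .
\end{equation}
A \emph{shear} of $f$ is a function $g(x,y)=f(x,y+\vartheta(x))$ with $\vartheta$ real and measurable. Shearing changes neither $|\hat f|$ nor the norms $\|f(x,\cdot)\|_q$. For dyadic $\de\le\rho\le1$ and $V\subset\Om^*$, define
\begin{equation}\label{defS}
S_f(\de,\rho;V):=\sup_{g}\bigg(\sum_{J\in\I_\rho}\int_V\Big(\sum_{I\in\I_\de:\,I\subset J}|T_Ig|^2\Big)^{p/2}dz\bigg)^{1/p},
\end{equation}
where $g$ runs over the shears of $f$.

\begin{theorem}\label{env}
Let $n\ge2$ and $4\le p\le p_n$, and assume \eqref{H}. For all $\e>0$, $N\ge1$, $R\ge1$ and all $f$ of frequency $R$,
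\[
\|Tf\|_{L^p(\Om)}\le CR^\e\sup_{\substack{\de\le\rho\le1\\ \de\rho^{n-1}\le R^{-1}}}S_f(\de,\rho;\Om^*)+CR^{-N}|\Om^*|^{1/p}\|f\|_2 .
\]
The constant $C$ depends only on $n,p,\e,N$ and the constants in \eqref{H}.
\end{theorem}

The following heuristic explains the name. The parameters $z$ whose curves stay within $\rho^n$ of a given curve over $J$ form a box $U$ of dimensions $\rho^n\times\rho^{n-1}\times\dots\times1$ in jet coordinates. These boxes are the wave envelopes. When $\de\rho^{n-1}=R^{-1}$, the intervals $I\subset J$ are the shortest ones for which the functions $T_If$ are essentially orthogonal on $U$. So the inner sum in \eqref{defS} records the $L^2$ density of $T_Jf$ on $U$. The supremum over shears replaces the usual weight functions.

\subsection{Comparison to previous work}

For $n=2$, Theorem \ref{env} is a variant of the estimates in \cite{GWZ,GLMX}. For $p>4$, the wave envelope estimate of \cite{GMO} measures an $\ell^{p/2}$ sum in $L^2$. It loses the power $\frac12-\frac2p$ of the number of caps, which our problem does not allow. Theorem \ref{env} keeps an $\ell^2$ sum and loses only $R^\e$. This is possible because our waves can be cut into pieces shorter than $R^{-1/n}$.

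The alternation between a high/low step and a rescaled estimate for a curve follows \cite[Section 8]{GMO}, which builds on \cite{GWZ,GMW,M,GM}. The radial localization that reduces a cone to a curve is due to Pramanik and Seeger \cite{PS}, and coefficients are frozen in the manner of Beltran, Hickman and Sogge \cite{BHS}. Lemma \ref{wdec} is a form of the refined decoupling argument of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{CLPY} for a weighted version for the moment curve.

\section{Reduction of Theorem \ref{main} to the main estimate}\label{sec:red}

By a partition of unity and an affine change of $x$, we may assume that $a$ is supported in $(0,1)\times\Om$, where $\Om$ is a ball for which \eqref{H} holds. Since $|\nabla_z\phi|\gtrsim1$, a local change of variables gives
\begin{equation}\label{triv}
\|Tf\|_{L^p(\Om)}\lesssim\|f\|_p,\qquad1\le p\le\infty .
\end{equation}
Expanding $a(\cdot,z)$ in a Fourier series, we obtain
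\begin{equation}\label{series}
|Af|\le1_\Om\sum_{j\in\mathbb Z}C_j\,|T(e^{2\pi ijx}f)|,\qquad\sum_jC_j<\infty .
\end{equation}
Suppose we know that
\begin{equation}\label{freq}
\|TP_Rf\|_{L^p(\Om)}\lessapprox R^{-\si(p,n)}\|f\|_p .
\end{equation}
By \eqref{series}, the same bound holds for $AP_R$. A first derivative of $AP_Rf$ is a sum of operators of the form \eqref{defA} applied to $P_Rf$ and $\partial_yP_Rf$, so it satisfies the bound with an extra factor $R$. Hence
\[
\|AP_Rf\|_{L^p_\si}\lessapprox R^{\si-\si(p,n)}\|f\|_p,\qquad 0\le\si\le1,
\]
which is summable over dyadic $R\ge1$ when $\si<\si(p,n)$. The frequencies $|\eta|\le1$ are mapped to $L^p_1$ by \eqref{triv}. This proves \eqref{mainineq}.

By interpolation, it is enough to prove \eqref{freq} for $p=p_0,\dots,p_n$, since $p=\infty$ is covered by \eqref{triv}. We are left with the following statement.

\begin{theorem}[Main estimate]\label{mainest}
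Assume \eqref{H}, and let $0\le k\le n$. For $R\ge1$,
\[
\int_\Om|TP_Rf|^{p_k}\lessapprox R^{-k}\|f\|_{p_k}^{p_k}.
\]
The constant depends only on $n$, $\e$, the constants in \eqref{H} and an upper bound for the diameter of $\Om$.
\end{theorem}

\section{Set-up for the high/low iteration}\label{sec:setup}

\subsection{Estimates for the moment curve}

We use two known theorems.

\begin{theorem}\label{known}
For each $d\ge1$ there is $c_d>0$ with the following property. Let $K$ be a power of $2$. For $0\le j<K$, let $F_j$ be a Schwartz function on $\R^d$ with Fourier support in the $c_dK^{-d}$-neighborhood of $\gamma_d([j/K,(j+1)/K])$. Then for every $\e>0$,
\begin{align}
\Big\|\sum_jF_j\Big\|_s&\le C_\e K^\e\Big(\sum_j\|F_j\|_s^2\Big)^{1/2},&&2\le s\le d(d+1),\label{BDG}\\
\Big\|\sum_jF_j\Big\|_p&\le C_\e K^\e\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_p,&&2\le p\le p_d.\label{GM}
\end{align}
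\end{theorem}

For $d=1$ both follow from Plancherel's theorem. Inequality \eqref{BDG} is due to Bourgain, Demeter and Guth \cite{BDG}. Inequality \eqref{GM} is the C\'ordoba--Fefferman estimate for $d=2$, Maldague's theorem \cite{M} for $d=3$, and the theorem of Guth and Maldague \cite[Theorem 1]{GM} in general. Both inequalities are invariant under invertible linear maps. By Fubini's theorem they persist when $F_j$ depends on additional variables.

\subsection{Scales and radial localization}

Until the end of Section \ref{sec:iter} we work under the hypotheses of Theorem \ref{env}. We may take $\e$ small in terms of $n$, with $1/\e$ an integer. Since $|Tf|\lesssim R^{1/2}\|f\|_2$, we may take $R$ large. Let $K$ be the power of $2$ in $[R^{\e^2},2R^{\e^2})$, and put
\[
K_1:=K^{1/\e},\qquad D:=K^{n+3},\qquad D_1:=K_1^{n+2}.
\]
A \emph{scale} is a number $K^{-i}$ with $i\ge0$ an integer. Implicit constants may depend on $\e$ and $N$, but the exponents in $K^{O(1)}$ and $R^{O(\e)}$ involve only constants depending on $n$.

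Split $f$ smoothly into $O(D_1)$ pieces whose $\eta$-supports lie in intervals of length $R/D_1$. Each piece is the convolution of $f$ in $y$ with a function of bounded $L^1$ norm. Translations in $y$ are shears, so by Minkowski's inequality the quantity \eqref{defS} for a piece is $O(S_f)$. At the cost of a factor $R^{O(\e)}$, we may therefore assume
\begin{equation}\label{radial}
\|f\|_2=1,\qquad\hat f(x,\eta)=0\ \text{ unless }\ |\eta-\eta_0|\le R/D_1,
\end{equation}
where $R/2\le|\eta_0|\le2R$. For every shear $g$ of $f$,
\begin{equation}\label{super}
T_Ig(z)=\int_I\int e^{i\eta\phi(x,z)}\hat g(x,\eta)\,d\eta\,dx,\qquad\|\hat g\|_1\lesssim R^{1/2}.
\end{equation}
We abbreviate $S=S_f$ and $\Err:=R^{-N}|\Om^*|^{1/p}$.

The letter $V$ denotes an $O(K^{-1})$-neighborhood of $\Om$, and $V^+$ denotes an $O(K^{-1})$-neighborhood of $V$. We enlarge $V$ only $O_\e(1)$ times, so all these sets lie within $c_0/2$ of $\Om$.

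\subsection{Rescaling}

By \eqref{H} and the inverse function theorem, there is $0<c_1<c_0/4$ such that, for $z^*\in V$ and $x\in[0,1]$, the jet map $z\mapsto(\partial_x^j\phi(x,z))_{j=0}^n$ is a bi-Lipschitz diffeomorphism on $B(z^*,2c_1)$. The derivatives of its inverse are uniformly bounded. Given $J\in\I_\rho$, we use on this ball the coordinates
\[
w_j:=\rho^{j-n}\partial_x^j\phi(x_J,z),\qquad0\le j\le n .
\]
All derivatives of positive order of $z=z(w)$ are bounded, and $dz\sim\rho^{n(n+1)/2}dw$. Define
\[
\phi_J(t,w):=\rho^{-n}\phi(x_J+\rho t,z(w))
=\Gamma(t)\cdot w+\rho\int_0^t\frac{(t-u)^n}{n!}\,\partial_x^{n+1}\phi(x_J+\rho u,z(w))\,du .
\]
The second equality is Taylor's formula. It shows that
\begin{equation}\label{model}
\big|\partial_t^j\partial_w^\alpha\big(\phi_J(t,w)-\Gamma(t)\cdot w\big)\big|\lesssim_{j,\alpha}\rho,\qquad 0\le t\le1,\quad j\ge0,\quad|\alpha|\ge1 .
\end{equation}

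For $L\le K^{-1}$, a \emph{$(J,L)$-cell} $Q$ is a cube of side $L$ in one of these coordinate systems. We identify $Q$ and its double $2Q$ with the corresponding sets of $z$, which have diameter $O(L)$. The set $V$ can be covered by $(J,L)$-cells whose doubles lie in $V^+$ and have bounded overlap. To see this, cover $V$ by balls $B(z^*,c_1)$ with $c_1$-separated centers in $V$, and in each chart take the lattice cubes that meet $V\cap B(z^*,c_1)$. Since the Jacobian is comparable to a constant, an inequality between integrals on a cell may be proved with $dw$ in place of $dz$.

Let $0\le\chi_Q\le1$ be a standard bump function that equals $1$ on $Q$ and is supported in $2Q$.

\begin{lemma}\label{freeze}
Let $Q$ be a cube of side $L\le1$ and let $\Xi\subset\R^{n+1}$ be bounded. Suppose that $F(w)=\int e^{i\Phi_\lambda(w)}\,dm(\lambda)$ on $2Q$, where $m$ has total variation $O(R)$. Suppose also that each $\Phi_\lambda$ is real and that, for some $\xi_\lambda\in\Xi$,
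\[
|\partial^\alpha(\Phi_\lambda(w)-\xi_\lambda\cdot w)|\lesssim_\alpha L^{-1},\qquad|\alpha|\ge1 .
\]
Then there is a Schwartz function $\widetilde F$ with Fourier support in the $K/L$-neighborhood of $\Xi$ such that $\|\chi_QF-\widetilde F\|_s\le\rap|Q|^{1/s}$ for $1\le s<\infty$.
\end{lemma}

\begin{proof}
After $Q$ is mapped to the unit cube, the functions $\chi_Qe^{i(\Phi_\lambda-\xi_\lambda\cdot w)}$ form a bounded subset of $C_c^\infty$. Cutting their Fourier transforms off smoothly to $|\xi|\le K$ changes them by $\rap$ in $L^s$. Scale back, multiply by $e^{i\xi_\lambda\cdot w}$ and integrate in $\lambda$.
\end{proof}

\subsection{The square function step}

\begin{proposition}\label{sq}
Let $\de\le D_1^{-1}$ be a scale with $R\de^n\ge KD_1$. Then
\[
S(\de,\de;V)\lesssim K\,S(\de/K_1,1;V^+)+\Err .
\]
\end{proposition}

\begin{proof}
Fix a shear $g$, an interval $J\in\I_\de$, and a $(J,L)$-cell $Q$ with $L:=D_1/(R\de^n)\le K^{-1}$. For $x=x_J+\de t$, the phase in \eqref{super} is $\eta\de^n\phi_J(t,w)$. By \eqref{radial} and \eqref{model}, for $|\alpha|\ge1$,
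\[
\big|\partial_w^\alpha\big(\eta\de^n\phi_J(t,w)-\eta_0\de^n\Gamma(t)\cdot w\big)\big|\lesssim R\de^n(D_1^{-1}+\de)\lesssim L^{-1}.
\]
Apply Lemma \ref{freeze} to $T_Ig$ for each $I\in\I_{\de/K_1}$ with $I\subset J$. After division by $\eta_0\de^n$, the resulting Fourier supports lie within $O(K/D_1)=O(K_1^{-n-1})$ of consecutive arcs of $\Gamma$ of parameter length $K_1^{-1}$. We freeze $w_0$ and apply \eqref{GM} with $K_1$ arcs. As $K_1^\e=K$, this gives
\[
\int_Q|T_Jg|^p\lesssim K^p\int_{2Q}\Big(\sum_{I\subset J}|T_Ig|^2\Big)^{p/2}+\rap|Q| .
\]
Sum over $Q$ and $J$, and use $\sum_JX_J^{p/2}\le(\sum_JX_J)^{p/2}$ for $X_J\ge0$.
\end{proof}

\section{A Kakeya-type estimate at each intermediate scale}\label{sec:kak}

For a scale $\de\ge R^{-1}$, let $\rho(\de)$ be the largest scale not exceeding $\max\{\de,(R\de)^{-1/(n-1)}\}$. Then $\de\le\rho(\de)\le1$, and
\begin{equation}\label{rho}
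\rho(\de)=\de\ \text{ if }R\de^n\ge1,\qquad\qquad\de\rho(\de)^{n-1}\le R^{-1}\ \text{ if }R\de^n<1 .
\end{equation}
The next proposition plays the part of the $L^2$ Kakeya-type estimates in \cite{GWZ,GMO}.

\begin{proposition}\label{kak}
For every scale $\de$ with $R^{-1}\le\de\le D_1^{-1}$,
\[
S(\de,1;V)\lesssim S(\de/K,1;V^+)+K^{O(1)}S(\de/K,\rho(\de);V^+)+\Err .
\]
\end{proposition}

It is essential that the first term on the right carries no power of $K$. In the proof we fix $\de$ and a shear $g$ of $f$, and set
\[
r:=p/2,\qquad s:=p-2 .
\]
Since $4\le p\le p_n$ and $n(n-1)-(p_n-2)=(n-1)(n-2)/2$, we have
\begin{equation}\label{exps}
2\le r\le s\le n(n-1),\qquad r-s=1-s/2 .
\end{equation}

\subsection{The high/low decomposition}

Let $l$ be a large integer, to be chosen in terms of $\e$ and $N$. For $h=(h_0,\dots,h_l)\in\R^{l+1}$, define
\[
g_h(x,y):=g\Big(x,\ y+R^{-1}\sum_{j=0}^lh_j\tau^j\Big),\qquad x=x_I+\de\tau\in I,\quad I\in\I_\de .
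\]
Each $g_h$ is a shear of $f$. For $I\in\I_\de$, let $I',I''$ run over the intervals of $\I_{\de/K}$ inside $I$, and put
\[
H_I(z,h):=\sum_{I'}|T_{I'}g_h(z)|^2,\qquad
O_I(z,h):=\sum_{\dist(I',I'')\ge\de/K}T_{I'}g_h(z)\,\overline{T_{I''}g_h(z)} .
\]
The function $O_I$ is real, and
\begin{equation}\label{hilo}
|T_Ig(z)|^2\le3H_I(z,0)+O_I(z,0),\qquad|O_I|\le KH_I .
\end{equation}
By \eqref{super},
\begin{equation}\label{Oint}
O_I(z,h)=\int e^{i(\eta\phi(x,z)-\eta'\phi(x',z))}\,e^{i\zeta\cdot h}\,\hat g(x,\eta)\,\overline{\hat g(x',\eta')}\,dx\,dx'\,d\eta\,d\eta',\qquad
\zeta_j:=\frac{\eta\tau^j-\eta'\tau'^j}R .
\end{equation}
Here $x=x_I+\de\tau$ and $x'=x_I+\de\tau'$ range over a subset of $I\times I$ on which $|\tau-\tau'|\ge K^{-1}$. We have $R\zeta_1=\eta(\tau-\tau')+(\eta-\eta')\tau'$, so \eqref{radial} gives
\begin{equation}\label{zeta}
|\zeta_1|\ge\frac1{2K}-\frac2{D_1}\ge\frac1{4K},\qquad|\zeta_j|\le4\quad(0\le j\le l).
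\end{equation}

Take a smooth partition of unity on the set \eqref{zeta} by bump functions $\psi_{\mu,\nu}$ adapted to, and supported in, boxes
\begin{equation}\label{box}
|\zeta_0-\mu|\le\frac{|\mu|+\de}D,\qquad|\zeta_1-\nu|\le\frac1D,\qquad|\zeta_j|\le5\quad(j\ge2),
\end{equation}
where $|\mu|\le4$ and $(4K)^{-1}\le|\nu|\le4$. The number $K_0$ of pairs $(\mu,\nu)$ is $O(D^2\log R)$, so $K_0\lesssim K^{O(1)}$.

Fix a pair and write $\psi_{\mu,\nu}(\zeta)=\int\Psi(h)e^{i\zeta\cdot h}dh$. Then $|\Psi|\lesssim\omega$, where
\[
\omega(h):=\frac{|\mu|+\de}{D^2}\,(1+\|h\|)^{-l-2},\qquad
\|h\|:=\frac{|\mu|+\de}D|h_0|+\frac1D|h_1|+\sum_{j\ge2}|h_j| .
\]
Note that $\int\omega\sim1$. With $\beta:=R^{-2N-2}$, define
\[
F_I(z):=\int O_I(z,h)\Psi(h)\,dh,\qquad G_I(z):=\beta+\int H_I(z,h)\,\omega(h)\,dh .
\]
For a dyadic interval $J$ of length at least $\de$, let $F_J:=\sum_{I\subset J}F_I$ and $G_J:=\sum_{I\subset J}G_I$.

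The function $F_I$ is given by \eqref{Oint} with $\psi_{\mu,\nu}(\zeta)$ in place of $e^{i\zeta\cdot h}$. Hence its sum over all pairs $(\mu,\nu)$ is $O_I(\cdot,0)$. By \eqref{hilo},
\begin{equation}\label{major}
|F_J|\lesssim KG_J .
\end{equation}
Since each $g_h$ is a shear and $\#\I_\de\le R$, Minkowski's inequality in $h$ gives, for every scale $\rho\ge\de$,
\begin{equation}\label{Gnorm}
\Big(\sum_{J\in\I_\rho}\int_{V^+}G_J^r\Big)^{1/r}\lesssim S(\de/K,\rho;V^+)^2+R^{-1}\Err^2 .
\end{equation}

\subsection{Weighted decoupling for the high part}

Call a scale $\rho$ \emph{good} if
\[
K^2D\,\rho(\de)\le\rho\le D^{-1}\qquad\text{and}\qquad\frac{\rho|\mu|}{\de|\nu|}\notin(D^{-1},1).
\]
Because $D=K^{n+3}$, all but $O_n(1)$ of the scales in $[\rho(\de),1]$ are good. A good scale satisfies
\begin{equation}\label{good}
\de/\rho\le D^{-1},\qquad R\de\rho^{n-1}\ge KD .
\end{equation}

\begin{lemma}\label{wdec}
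If $\rho$ is good and $J\in\I_\rho$, then
\[
\int_V|F_J|^sG_J^{r-s}\lesssim K^{\e^2}\sum_{J'\in\I_{\rho/K}:\,J'\subset J}\int_{V^+}|F_{J'}|^sG_{J'}^{r-s}+\rap|\Om^*| .
\]
\end{lemma}

\begin{proof}
Put
\[
\Lambda:=R\rho^n\big(|\mu|+\de/\rho\big),\qquad L:=D/\Lambda .
\]
By \eqref{good}, $L\le K^{-1}$. Fix a $(J,L)$-cell $Q$.

\medskip
\noindent\emph{Step 1. The weights are comparable to constants on $2Q$.}
Let $I\in\I_\de$ with $I\subset J$, let $z,z'\in2Q$, and set $\Delta(x):=\phi(x,z')-\phi(x,z)$. By \eqref{model}, $|\Delta^{(j)}|\lesssim_j\rho^{n-j}L$ on $J$. So the numbers $h'_j:=R\de^j\Delta^{(j)}(x_I)/j!$ satisfy
\[
|h'_j|\lesssim R\rho^nL\,(\de/\rho)^j=\frac{D\,(\de/\rho)^j}{|\mu|+\de/\rho}.
\]
The right side is at most $D/(|\mu|+\de)$ for $j=0$, at most $D$ for $j=1$, and at most $D\de/\rho\le1$ for $j\ge2$. Thus $\|h'\|\lesssim1$, and $\omega(h-h')\sim\omega(h)$ for all $h$.

By \eqref{H} we also have $|\Delta^{(l+1)}|\lesssim1$. Therefore
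\[
\Delta(x_I+\de\tau)=R^{-1}\sum_{j=0}^lh'_j\tau^j+O(\de^{l+1}),\qquad0\le\tau\le1 .
\]
It follows from \eqref{super} that $T_{I'}g_h(z')=T_{I'}g_{h+h'}(z)+O(R^{3/2}\de^{l+1})$, and so
\[
H_I(z',h)\le2H_I(z,h+h')+O(KR^3\de^{2l+2}).
\]
Since $\de\le R^{-\e}$, we can fix $l=l(\e,N)$ so that the last term is $O(\beta)$. Integrating against $\omega$ gives $G_I(z')\lesssim G_I(z)$. The same then holds for $G_{J'}$ and $G_J$.

\medskip
\noindent\emph{Step 2. The frequencies lie near a curve.}
Write $x_I=x_J+\rho t_I$. In the coordinates $w$, the phases occurring in $F_I$ are
\[
\Phi(w)=\rho^n\Big(\eta\,\phi_J\big(t_I+\tfrac\de\rho\tau,w\big)-\eta'\phi_J\big(t_I+\tfrac\de\rho\tau',w\big)\Big),
\]
with $\zeta$ in the box \eqref{box}. For $|\alpha|\ge1$, Taylor expansion at $t_I$ and \eqref{model} give
\[
\partial^\alpha\Phi=R\rho^n\Big(\zeta_0\,\partial_w^\alpha\phi_J(t_I,w)+\zeta_1\frac\de\rho\,\partial_t\partial_w^\alpha\phi_J(t_I,w)+O\big(\de^2/\rho^2\big)\Big).
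\]
The remainder contributes $O(\Lambda\de/\rho)$. Replacing $\phi_J$ by $\Gamma(t)\cdot w$ costs $O(\Lambda\rho)$, and replacing $(\zeta_0,\zeta_1)$ by $(\mu,\nu)$ costs $O(\Lambda/D)$. All three errors are $O(L^{-1})$. Hence Lemma \ref{freeze} applies to each $F_{J'}$, with the frequencies
\[
a_0\Gamma(t_I)+a_1\Gamma'(t_I)\quad(I\subset J'),\qquad a_0:=R\rho^n\mu,\quad a_1:=R\rho^{n-1}\de\nu,
\]
and with neighborhoods of radius $K\Lambda/D$. The coefficients do not depend on $I$, and $\Lambda/K\lesssim|a_0|+|a_1|\lesssim\Lambda$.

\medskip
\noindent\emph{Step 3. Decoupling.}
As $\rho$ is good, either $|a_0|\ge|a_1|$ or $|a_0|\le|a_1|/D$.

In the first case, write $\Gamma'=\Sigma\Gamma$, where $\Sigma$ is the nilpotent shift matrix. The inverse of $a_0\mathrm{Id}+a_1\Sigma$ has norm $O(|a_0|^{-1})=O(K/\Lambda)$. It carries the Fourier supports of the functions $\widetilde F_{J'}$ to within $O(K^2/D)=O(K^{-n-1})$ of consecutive arcs of $\Gamma=(1,\gamma_n)$ of parameter length $K^{-1}$. So \eqref{BDG} applies with $d=n$.

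In the second case, $|a_0|\lesssim\Lambda/D$ and $|a_1|\gtrsim\Lambda/K$. After division by $a_1$, the supports lie within $O(K^{-n-1})$ of the corresponding arcs of $\Gamma'=(0,1,\gamma_{n-1})$. So \eqref{BDG} applies with $d=n-1$.

By \eqref{exps}, the exponent $s$ is admissible in both cases, and we obtain
\[
\int_Q|F_J|^s\lesssim K^{\e^2}\Big(\sum_{J'}\|F_{J'}\|_{L^s(2Q)}^2\Big)^{s/2}+\rap|Q| .
\]
Let $c_{J'}$ be the value of $G_{J'}$ at the center of $Q$. By H\"older's inequality,
\[
\Big(\sum_{J'}\|F_{J'}\|_{L^s(2Q)}^2\Big)^{s/2}\le\Big(\sum_{J'}c_{J'}\Big)^{s/2-1}\sum_{J'}c_{J'}^{1-s/2}\int_{2Q}|F_{J'}|^s .
\]
Divide by $(\sum_{J'}c_{J'})^{s/2-1}$. The error term remains $\rap|Q|$ because $c_{J'}\ge\beta$. Now use Step 1 and $r-s=1-s/2$, and sum over the cells.
\end{proof}

\subsection{Proof of Proposition \ref{kak}}

Write $F=F_{[0,1)}$ and $G=G_{[0,1)}$. We pass from the scale $1$ to the scale $\rho(\de)$ in at most $\e^{-2}$ steps. At a good scale we use Lemma \ref{wdec}. At each of the other $O_n(1)$ scales we use
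\[
|F_J|^sG_J^{r-s}\le K^s\sum_{J'\subset J}|F_{J'}|^sG_{J'}^{r-s},
\]
which holds because $G_J\ge G_{J'}$ and $r\le s$. At the last scale we apply \eqref{major}. The outcome is
\begin{equation}\label{iterated}
\int_V|F|^sG^{r-s}\lesssim K^{O(1)}\sum_{J\in\I_{\rho(\de)}}\int_{V^+}G_J^r+\rap|\Om^*| .
\end{equation}
Considering separately the points where $|F|\le G/K_0$ and the points where $|F|>G/K_0$, we see that
\[
|F|^r\le K_0^{-r}G^r+K_0^{s-r}|F|^sG^{r-s}.
\]
Together with \eqref{Gnorm} and \eqref{iterated}, this gives
\[
\|F\|_{L^r(V)}\lesssim K_0^{-1}S(\de/K,1;V^+)^2+K^{O(1)}S(\de/K,\rho(\de);V^+)^2+K^{O(1)}R^{-1}\Err^2 .
\]
Sum over the $K_0$ pairs $(\mu,\nu)$ and use \eqref{hilo}. Since $K^{O(1)}\le R$, we get
\[
\Big\|\sum_{I\in\I_\de}|T_Ig|^2\Big\|_{L^r(V)}\lesssim S(\de/K,1;V^+)^2+K^{O(1)}S(\de/K,\rho(\de);V^+)^2+\Err^2 .
\]
Take square roots and then the supremum over $g$. \qed

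\section{Proof of Theorem \ref{env}}\label{sec:iter}

Let $X$ be the sum of $\Err$ and the supremum in Theorem \ref{env}. By the Cauchy--Schwarz inequality,
\[
\|Tf\|_{L^p(\Om)}\le D_1^{1/2}S(D_1^{-1},1;V).
\]
For a scale $\de\le D_1^{-1}$ we distinguish four cases.

\smallskip
\noindent(i) Suppose $R\de^n\ge K^{n+1}D_1$. Then $\rho(\de)=\de$, and $S(\de/K,\de;V^+)\le K^{1/2}S(\de/K,\de/K;V^+)$ by H\"older's inequality. Proposition \ref{kak}, followed by Proposition \ref{sq} at the scale $\de/K$, gives
\[
S(\de,1;V)\lesssim S(\de/K,1;V^+)+K^{O(1)}S\big(\de/(KK_1),1;V^+\big)+K^{O(1)}X .
\]

\noindent(ii) Suppose $1\le R\de^n<K^{n+1}D_1$. We use $S(\de,1;V)\le D_1^{1/2}S(\de/D_1,1;V)$. The new scale satisfies $R(\de/D_1)^n<1$.

\smallskip
\noindent(iii) Suppose $R\de^n<1$ and $\de\ge R^{-1}$. By Proposition \ref{kak} and \eqref{rho},
\[
S(\de,1;V)\lesssim S(\de/K,1;V^+)+K^{O(1)}X .
\]

\noindent(iv) Suppose $\de<R^{-1}$. Then $S(\de,1;V)\le X$ by definition.

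\smallskip
Starting from $\de=D_1^{-1}$, we apply these inequalities until only multiples of $X$ remain. Each step reduces $\de$ by a factor of at least $K$. So every branch of the recursion has length $O(\e^{-2})$, and there are $O_\e(1)$ branches. Along one branch, case (ii) occurs at most once. The second term in (i) is chosen at most $1/\e$ times, because it reduces $\de$ by a factor of at least $K_1\ge R^\e$. Therefore
\[
\|Tf\|_{L^p(\Om)}\lesssim D_1K^{O(1/\e)}X\lesssim R^{O(\e)}X .
\]
Since $\e$ and $N$ are arbitrary, the theorem follows. \qed

\section{Proof of Theorem \ref{mainest}}\label{sec:ind}

The wave envelope estimate turns a bound at $p_{n-1}$ into a bound at $p_n$, with a gain of $R^{-1}$.

\begin{proposition}\label{step}
Let $n\ge2$, $p=p_n$ and $q=p_{n-1}$, and assume \eqref{H}. Suppose that $\int_{\Om^*}|Tg|^q\le B\|g\|_q^q$ for all $g$ of frequency $R$. Then for all $f$ of frequency $R$ and all $\e,N>0$,
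\[
\int_\Om|Tf|^p\lesssim R^{-1+\e}B\,\|f\|_\infty^n\|f\|_q^q+R^{-N}|\Om^*|\,\|f\|_2^p .
\]
The constant does not depend on the size of $\Om$.
\end{proposition}

\begin{proof}
Let $g$ be a shear of $f$, let $\de\le\rho$ with $\de\rho^{n-1}\le R^{-1}$, and let $J\in\I_\rho$. Since $|T_Ig|\le\de\|f\|_\infty$ and $n\ge2$,
\[
\Big(\sum_{I\subset J}|T_Ig|^2\Big)^{n/2}\le(\de\rho)^{n/2}\|f\|_\infty^n\le\de\rho^{n-1}\|f\|_\infty^n\le R^{-1}\|f\|_\infty^n .
\]
Applying the hypothesis to $\sum_{I\subset J}\pm1_I(x)g(x,y)$ and using Khintchine's inequality, we get
\[
\int_{\Om^*}\Big(\sum_{I\subset J}|T_Ig|^2\Big)^{q/2}\lesssim B\|f\|_{L^q(J\times\R)}^q .
\]
As $p=q+n$, summing over $J$ gives $S_f(\de,\rho;\Om^*)^p\lesssim R^{-1}B\|f\|_\infty^n\|f\|_q^q$. Now apply Theorem \ref{env}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainest}]
We use induction on $k$, proving the statement for all $n\ge k$ at once. The case $k=0$ is \eqref{triv}.

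For a given $k$ it suffices to treat $n=k$. Indeed, we can cover $[0,1]\times\Om$ by $O(1)$ products of a short interval and a small cube, such that a fixed minor of order $k+1$ of $(\nabla_z\phi,\dots,\partial_x^k\nabla_z\phi)$ is bounded below on the interval times the doubled cube. We freeze the other $n-k$ coordinates of $z$, rescale the interval to $[0,1]$, and integrate the resulting uniform estimates in the frozen coordinates.

Let $k=n=1$ and let $f$ have frequency $R$. As above, we may restrict $x$ to a short interval and replace $1_\Om$ by a bump function $\chi$ with small support. Then
\[
z\mapsto(u,v):=\Big(\phi(x,z),\ \frac{\phi(x',z)-\phi(x,z)}{x'-x}\Big)
\]
is a diffeomorphism with bounds uniform in $x,x'$. Hence
\[
\int f(x,\phi(x,z))\overline{f(x',\phi(x',z))}\chi(z)\,dz=\iint f(x,u)\overline{f(x',u+(x'-x)v)}\,\chi_{x,x'}(u,v)\,du\,dv,
\]
where the functions $\chi_{x,x'}$ form a bounded set in $C_c^\infty$. We integrate by parts twice in $v$ when $R|x-x'|\ge1$, and apply the Cauchy--Schwarz inequality in $u$. This bounds the integral by a constant times $(1+R|x-x'|)^{-2}\|f(x,\cdot)\|_2\|f(x',\cdot)\|_2$. Integration in $x,x'$ gives $\int|Tf|^2\chi\lesssim R^{-1}\|f\|_2^2$.

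Let $k=n\ge2$ and $p=p_n$. After halving $c_0$, the induction hypothesis applies on $\Om^*$. So Proposition \ref{step} holds with $B\lessapprox R^{-(n-1)}$. For a set $E$ of finite measure it gives
\[
\int_\Om|TP_R1_E|^p\lessapprox R^{-n}|E|+R^{-N}|E|^{p/2}.
\]
If $|E|\le R^n$ and $N$ is large, the first term dominates. If $|E|>R^n$, the left side is $O(1)$, and hence $O(R^{-n}|E|)$. Thus $TP_R$ is of restricted type $(p,p)$ with constant $\lessapprox R^{-n/p}$. Real interpolation with the $L^\infty$ bound shows that its $L^{\tilde p}$ operator norm is $\lessapprox R^{-n/\tilde p}$ for each $\tilde p>p$. We interpolate once more with the $L^1$ bound \eqref{triv}, and take $\tilde p$ close to $p$ in terms of $\e$.
\end{proof}

This proves the estimate in Theorem \ref{main}.

\section{Proof of Theorem \ref{ellipse}}\label{sec:ell}

Write $z=(b,M)$. The operator $\mathcal E$ commutes with translations, and $\mathcal Ef(b,M)$ involves only the values of $f$ within a bounded distance of $b$. So we may insert a smooth compactly supported cutoff in $b$. After a partition of unity, and possibly an interchange or reflection of the axes, each piece has the form \eqref{defA}. Here $n=3$ in case (a) and $n=4$ in case (b).

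\subsection{The nondegenerate part}

The ellipse has the equation $|M^{-1}((x,y)-b)|^2=1$. Differentiate it in a direction $(\dot b,\dot M)\neq0$. At the point $b+M\mathbf e$, where $\mathbf e=(\cos\theta,\sin\theta)$, the corresponding derivative of $\phi$ is a smooth nonvanishing multiple of
\begin{equation}\label{trig}
\langle\mathbf e,M^{-1}\dot b\rangle+\langle\mathbf e,M^{-1}\dot M\mathbf e\rangle .
\end{equation}
So \eqref{nondeg} fails at a point exactly when one of the functions \eqref{trig} has a zero of order at least $n+1$ there.

The function \eqref{trig} is not identically zero. Otherwise $\dot b=0$ and $M^{-1}\dot M+\dot MM^{-1}=0$, and diagonalizing $M$ shows that $\dot M=0$. Being a trigonometric polynomial of degree at most $2$, it has no zero of order $5$. Thus the estimate in (b) follows from Theorem \ref{main}.

In case (a), the functions \eqref{trig} span the same space as $1,\cos\theta,\sin\theta,\cos2\theta$. The Wronskian of these four functions is a nonzero multiple of $\sin2\theta$. So away from the four vertices Theorem \ref{main} gives every order below $\si(p,3)$, which is at least the claimed minimum.

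\subsection{The vertices}

It remains to treat an operator $A$ with
\[
\phi(x,z)=b_2+m_2\sqrt{1-u^2},\qquad u:=(x-b_1)/m_1,
\]
where $z=(b_1,b_2,m_1,m_2)$ lies in a compact set $Z\subset\R^2\times(0,\infty)^2$, and $|x-b_1|\le\ka_0$ on the support of the amplitude. We may take the constant $\ka_0$ as small as we wish.

At $u=0$, the derivatives of $(\phi,\phi_x,\phi_{xx})$ with respect to $b_2$, $b_1$ and $m_2$ are $(1,0,0)$, $(0,m_2m_1^{-2},0)$ and $(1,0,-m_1^{-2})$. So for fixed $m_1$ and small $u$ we have a nondegenerate family with $n=2$. Theorem \ref{mainest} and Fubini's theorem give the required bounds for $AP_R$ at $p=2$ and $p=4$. They also give
\begin{equation}\label{L4}
\int_{\{\dist(z,Z)\le c,\ \dist(b_1,X)\le c\}}|T_Xg|^4\,dz\lessapprox R^{-2}\|g\|_{L^4(X\times\R)}^4
\end{equation}
for a small constant $c$, every interval $X$ of length at most $c$, and every $g$ of frequency $R$ on $X\times\R$.

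By the interpolation arguments of Sections \ref{sec:red} and \ref{sec:ind}, part (a) follows once we prove
\begin{equation}\label{L8}
\int|AP_R1_E|^8\lesssim R^{-3+O(\e)}|E|\qquad\text{for }|E|\le R^3 .
\end{equation}

Let $\ka_1\sim R^{-1/4+\e}$ be dyadic. Split the amplitude smoothly into an inner piece, where $|x-b_1|\le4\ka_1$, and $O(\log R)$ outer pieces, where $2\ka\le|x-b_1|\le8\ka$ with $\ka_1\le\ka\le\ka_0$ dyadic. For the inner piece put $\ka=\ka_1$. Split each piece further by a partition of unity in $x$ subordinate to boundedly overlapping intervals $X$ of length $\ka$. For a given piece, each $z$ is associated with $O(1)$ such intervals. We remove the amplitudes by Fourier series on $X$, as in \eqref{series}. Then \eqref{L8} reduces to
\begin{equation}\label{piece}
\int_{Z_X}|T_Xf|^8\lesssim R^{-3+O(\e)}\|f\|_{L^4(X\times\R)}^4+\rap\|f\|_2^7
\end{equation}
for $f$ of frequency $R$ with $|f|\lesssim1$. Here $Z_X$ consists of the $z\in Z$ with $\dist(b_1,X)\le8\ka$, and for an outer piece we also require $\dist(b_1,X)\ge\ka$.

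We have $|T_Xf|\lesssim\ka$. For the inner piece, this and \eqref{L4} give \eqref{piece}. For an outer piece it suffices to show
\begin{equation}\label{L7}
\int_{Z_X}|T_Xf|^7\lessapprox\ka^{-1}R^{-3}\|f\|_{L^4(X\times\R)}^4+\rap\|f\|_2^7 .
\end{equation}

Write $X=[x_0,x_0+\ka]$ and $v_j:=\partial_x^j\phi(x_0,z)$. Direct computation gives
\[
\frac{\phi_x}{\phi_{xx}}=m_1u(1-u^2),\qquad\phi_{xx}=-\frac{m_2}{m_1^2(1-u^2)^{3/2}},\qquad\phi_{xxx}=\frac{3\phi_x}{m_1^2(1-u^2)^2}.
\]
By the first two identities, $(v_0,v_1,v_2,m_1)$ is a smooth coordinate system for small $|x_0-b_1|$, with $|v_1|\sim|x_0-b_1|$ and $-v_2\sim1$. By the third,
\begin{equation}\label{Theta}
\Theta(\xi,v_1,v_2,m_1):=\phi_{xxx}(x_0+\xi,z)=3m_1^{-2}(v_1+v_2\xi)+\Theta_2(\xi,v_1,v_2,m_1),
\end{equation}
where $\Theta_2$ is smooth, does not depend on $x_0$, and vanishes to second order on $\{\xi=v_1=0\}$. Set $w:=(\ka^{-4}v_0,\ka^{-3}v_1,\ka^{-2}v_2,m_1)$ and
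\[
\widetilde\phi(t,w):=\ka^{-4}\phi(x_0+\ka t,z)=w_0+w_1t+\frac{w_2t^2}2+\frac1{2\ka}\int_0^t(t-t')^2\,\Theta(\ka t',\ka^3w_1,\ka^2w_2,w_3)\,dt' .
\]
Let $\Om$ be the image of $Z_X$ in the coordinates $w$. We claim that $\widetilde\phi$ satisfies \eqref{H} with $n=3$, uniformly in $\ka$ and $X$.

On $Z_X$ we have $|\phi_x(x,z)|\sim\ka$ for all $x\in X$. Hence $|v_1+v_2\ka t|\sim\ka$ for $0\le t\le1$, and this persists on $\Om^*$ if $c_0$ is small. Every derivative of $\Theta(\ka t,\ka^3w_1,\ka^2w_2,w_3)$ is $O(\ka)$ there. For derivatives involving $t$, $w_1$ or $w_2$ this is the chain rule, and for derivatives in $w_3$ alone it follows from \eqref{Theta}. This gives the upper bounds in \eqref{H}. The chain rule also shows that the integral term contributes $O(\ka)$ to $\partial_t^j\partial_{w_i}\widetilde\phi$ for $i\le2$. So the determinant equals
\[
\ka^{-1}\partial_{m_1}\Theta+O(\ka)=-6m_1^{-3}\,\frac{v_1+v_2\ka t}\ka+O(\ka),
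\]
which has size $\sim1$ if $\ka_0$ is small. This proves the claim.

Let $\widetilde T$ be the operator associated with $\widetilde\phi$, and let $\widetilde f(t,y):=f(x_0+\ka t,\ka^4y)$. This function has frequency $\widetilde R:=R\ka^4\gtrsim R^{4\e}$, and
\[
T_Xf(z)=\ka\,\widetilde T\widetilde f(w),\qquad dz\sim\ka^9dw,\qquad\|\widetilde f\|_4^4=\ka^{-5}\|f\|_{L^4(X\times\R)}^4 .
\]
For small $c_0$ and $\ka_0$, the set $\Om^*$ corresponds to a subset of the domain in \eqref{L4}. So the hypothesis of Proposition \ref{step} holds for $\widetilde T$ with $B\lessapprox\ka^{-8}R^{-2}=\widetilde R^{-2}$. Since $|\Om^*|\le R^{O(1)}$, the proposition yields
\[
\int_{Z_X}|T_Xf|^7\lessapprox\ka^{16}\,\widetilde R^{-3}\,\ka^{-5}\|f\|_{L^4(X\times\R)}^4+\rap\|f\|_2^7 .
\]
This is \eqref{L7}, and the estimates in Theorem \ref{ellipse} are proved. \qed

\section{Sharpness of Theorems \ref{main} and \ref{ellipse}}\label{sec:sharp}

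We use Knapp examples, as in \cite[Section 2.3]{LLO}. The resulting exponents are those that appear in the work of Brandolini et al.\ \cite{BGG} on the average decay of Fourier transforms of measures on curves.

Suppose that \eqref{mainineq} holds for some $\si>0$. We may assume $a(x_0,z_0)=1$. Choose a Schwartz function $\psi$ with $\psi(0)=1$ and Fourier support in $[1,2]$. For a small $\ell\ge R^{-1}$, put
\[
f(x,y):=1_{[x_0,x_0+\ell]}(x)\,\psi\big(R(y-\phi(x,z_0))\big).
\]
Then $\|f\|_p^p\sim\ell/R$. Since $\nabla_z\phi\neq0$, integration by parts in $z$ shows that $\widehat{Af}$ and each of its derivatives are $\rap$ on $|\xi|\le cR$. Hence
\[
\|Af\|_p\lesssim R^{-\si}\|Af\|_{L^p_\si}+\rap\lesssim R^{-\si}\|f\|_p .
\]
On the other hand, if $c$ is small, then $|Af|\ge\ell/2$ on
\[
U:=\Big\{z:\ |z-z_0|\le c,\ \ \sup_{x_0\le x\le x_0+\ell}|\phi(x,z)-\phi(x,z_0)|\le c/R\Big\}.
\]
We conclude that
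\begin{equation}\label{nec}
R\,\ell^{p-1}|U|\lesssim R^{-\si p}.
\end{equation}

If $\ell$ is a small constant, then $|U|\gtrsim R^{-n-1}$, and \eqref{nec} gives $\si\le n/p$.

Next let $\ell=R^{-1/k}$ with $1\le k\le n$. By Taylor's formula, for a small $c'$ the set $U$ contains all $z$ with
\[
|z-z_0|\le c',\qquad|\partial_x^j\phi(x_0,z)-\partial_x^j\phi(x_0,z_0)|\le c'\ell^{k-j}\quad(0\le j<k).
\]
By \eqref{nondeg}, $|U|\gtrsim\ell^{k(k+1)/2}=R^{-(k+1)/2}$. Now \eqref{nec} gives $\si p\le\frac{p-1}k+\frac{k-1}2$, that is,
\[
\si\le\frac1k+\frac{k^2-k-2}{2kp}.
\]
So Theorem \ref{main} is sharp.

Multiplying $f$ and $\mathcal Ef$ by smooth cutoffs produces operators of the form \eqref{defA}. Hence Theorem \ref{ellipse}(b) is sharp, and the conditions $\si\le\frac12$ and $\si\le\frac3p$ are necessary in (a). For the remaining condition in (a), which is due to \cite{LLO}, place $x_0$ at a vertex of the ellipse $z_0$ and take $\ell=R^{-1/4}$. Change $v_j$ by at most $c'\ell^{4-j}$ for $j=0,1,2$, and change $m_1$ by at most $c'$. By \eqref{Theta}, $\phi_{xxx}$ changes by $O(c'\ell)$ on $[x_0,x_0+\ell]$, so the new parameter lies in $U$. Thus $|U|\gtrsim\ell^9$, and \eqref{nec} gives $\si\le\frac14+\frac1p$. \qed

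\end{document}
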